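\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{rmrk}[thrm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Nodal volume estimates for sublinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nodal set of a nontrivial solution of
$\dv(A\nabla u)+|u|^{q-2}u=0$, with $1\le q<2$ and $A$ Lipschitz, has locally finite $(n-1)$-dimensional measure. For the associated eigenvalue problem on a compact manifold we establish the analogue of Yau's conjecture on surfaces. In higher dimensions we obtain the sharp lower bound and a polynomial upper bound. The proofs rest on a doubling inequality whose constant does not depend on the eigenvalue. It comes from the positive term that a sublinear nonlinearity contributes to the Carleman estimates of R\"uland and of Banerjee and Manna.
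\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is concerned with the size of the zero sets of sign-changing solutions to sublinear elliptic equations. The model is the eigenvalue problem
\begin{equation}\label{eig}
-\Delta_g\vf=\la|\vf|^{q-2}\vf,\qquad \int_M|\vf|^q=1,\qquad \la>0,
\end{equation}
on a compact Riemannian manifold $(M,g)$ of dimension $n\ge2$, where $1\le q<2$. For $q=1$ the right hand side means $\la\operatorname{sgn}\vf$, with $\operatorname{sgn}0=0$. For $q>1$ the solutions are the critical points of the Dirichlet integral on the unit sphere of $L^q$, and they give the separable solutions of the porous medium equation. We refer to \cite{BF} and \cite{PW} for background.

\medskip

In the linear case $q=2$, Yau \cite{Y} conjectured that
\begin{equation}\label{yau}
c\sqrt\la\le \Hh^{n-1}(\{\vf=0\})\le C\sqrt\la .
\end{equation}
Br\"uning \cite{Br} proved the lower bound on surfaces, and Donnelly and Fefferman \cite{DF} proved both bounds for analytic metrics. Hardt and Simon \cite{HS} showed that nodal sets of linear equations with Lipschitz leading coefficients have locally finite measure; see also \cite{HL}. For smooth metrics, Logunov \cite{L1}, \cite{L2} obtained a polynomial upper bound and the sharp lower bound. According to the recent preprints \cite{O1}, \cite{O2}, \cite{O3}, the upper bound in \eqref{yau} holds on smooth surfaces and fails for some smooth metrics in dimensions three, four and five.

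\medskip

None of this applies when $q<2$, because the potential $|\vf|^{q-2}$ is infinite on the very set that one wants to measure. Even the fact that the nodal set has empty interior is recent, and is due to Soave and Weth \cite{SW}. R\"uland \cite{Ru} proved strong unique continuation, and showed that the nodal set has Lebesgue measure zero, by a Carleman estimate in which the nonlinearity is treated as part of the operator. Banerjee and Manna \cite{BM} established an estimate of this kind for parabolic equations. For the Euclidean Laplacian, Soave and Terracini \cite{ST} determined the possible vanishing orders. They also showed that the nodal set is a regular hypersurface away from a set of dimension at most $n-2$; see \cite{STo} for nonlinearities without homogeneity. These results give the dimension of the nodal set, but they do not control its area near the singular set. To our knowledge, it has remained open whether this area is locally finite when $n\ge3$, and neither inequality in \eqref{yau} was known for \eqref{eig} in any dimension $n\geq 2$.

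\medskip

Our first result is as follows.

\begin{thrm}\label{main}
Let $1\le q<2$. Let $M$ be a smooth closed connected manifold of dimension $n\geq 2$ with a Lipschitz Riemannian metric $g$. There are $c,C,\alpha>0$, depending only on $(M,g)$ and $q$, such that every weak solution of \eqref{eig} satisfies
\[
c\sqrt\la\le \Hh^{n-1}(\{\vf=0\})\le C\la^{\alpha/2}.
\]
If $n=2$ one can take $\alpha=1$, so that \eqref{yau} holds. The same is true on a smooth compact connected Riemannian manifold with boundary, under the Dirichlet or the Neumann condition.
\end{thrm}

In the Dirichlet case $\partial M$ is counted as part of the zero set, which makes no difference for large $\la$. The lower bound is optimal in every dimension, as functions of one variable on a flat torus show.

We deduce Theorem \ref{main} from a local result for weak solutions of
\begin{equation}\label{sub}
\dv(A(x)\nabla u)+f(x,u)=0,\qquad f(x,s)=a_+(x)s_+^{q-1}-a_-(x)s_-^{q-1}.
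\end{equation}
Here $1\le q<2$, $s_\pm=\max(\pm s,0)$, and $s_\pm^0$ stands for the indicator of $\{\pm s>0\}$. The matrix $A$ is symmetric, and for some $\Lambda\ge1$
\begin{equation}\label{coef}
\Lambda^{-1}\mathbb I\le A\le\Lambda \mathbb I,\qquad \Lambda^{-1}\le a_\pm\le\Lambda,\qquad |\nabla A|+|\nabla a_\pm|\le\Lambda .
\end{equation}
The case $q=1$ is the unstable two-phase membrane problem.

\begin{thrm}\label{local}
Let $u$ solve \eqref{sub} in $B_2\subset\R^n$, $n\ge2$, where \eqref{coef} holds, and suppose that
\begin{equation}\label{growth}
0<\int_{B_2}(u^2+|u|^q)\le D\int_{B_1}(u^2+|u|^q).
\end{equation}
Put $N_u=\|u\|_{L^q(B_1)}^{-(2-q)/2}$. There are $c,C,\alpha>0$, depending only on $n,q,\Lambda,D$, with $\alpha=1$ when $n=2$, such that
\begin{align}
\Hh^{n-1}(\{u=0\}\cap B_1)&\le C(1+N_u)^\alpha,\label{up}\\
\Hh^{n-1}(\{u=0\}\cap B_1)&\ge cN_u\qquad\text{if }N_u\ge C.\label{low}
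\end{align}
In particular, the zero set of any nontrivial solution of \eqref{sub} in a connected open set has locally finite $\Hh^{n-1}$ measure.
\end{thrm}

Both theorems depend on the following doubling inequality. Its last assertion has no linear counterpart, since for $q=2$ the doubling constant can be as large as $e^{c\sqrt\la}$.

\begin{thrm}\label{doub}
Under the assumptions of Theorem \ref{local}, let
\[
m(x,r)=\int_{B_r(x)}\big(r^{-2}u^2+|u|^q\big).
\]
There are $r_1,C>0$, depending only on $n,q,\Lambda,D$, such that for $x\in B_{7/4}$ and $0<r\le r_1$
\begin{equation}\label{dbl}
0<m(x,2r)\le C\,m(x,r),\qquad \int_{B_{2r}(x)}|u|^q\le C\int_{B_r(x)}|u|^q .
\end{equation}
In the setting of Theorem \ref{main}, the measure $|\vf|^q\,dV_g$ is doubling, with a constant that depends only on $(M,g)$ and $q$.
\end{thrm}

The mechanism behind Theorem \ref{doub} is taken from \cite{BM} and \cite{Ru}. When the nonlinearity is paired with the first order Carleman multiplier, the inequality $q<2$ produces a positive multiple of its primitive, proportional to the Carleman parameter. In those papers the parameter tends to infinity, and the outcome is unique continuation. We keep it fixed. The positive term then controls the mass of $|u|^q$ on a ball by data on a smaller ball, however fast $u$ oscillates. We use the Carleman computation in differential form. For the Laplacian and a constant parameter, this form is the Weiss-type monotonicity formula of \cite{ST}; see also \cite{We}.

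To pass from doubling to \eqref{up} we borrow three devices from the linear theory: the iterated covering of \cite{HS} and \cite{HL}, the counting of bad scales of Cheeger, Naber and Valtorta \cite{CNV}, and a recursion modelled on \cite{L1}. The sharp bound in the plane needs a further observation. After averaging over many local wavelengths, the stress-energy tensor of $u$ is, up to an integrating factor, the differential of a quasiconformal map. The Beltrami coefficient of this map is bounded by a number close to $q/2$. Astala's area distortion theorem \cite{As} then shows that the region of short wavelength is small. Quasiconformal maps have entered nodal geometry before in a different role, for instance in \cite{NPS}. The gain of integrability for positive divergence-free tensors is the subject of \cite{Se}.

We do not know whether $\alpha=1$ is admissible when $n\ge3$. Our constants degenerate as $q\to2$, so nothing follows about linear eigenfunctions.

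\medskip

Section \ref{s2} contains the basic identities and the results that we quote. The three theorems are proved in Section \ref{s3}, in reverse order.

\section{Notations and Preliminaries}\label{s2}

We write $B_r(x)$ for the open Euclidean ball, $B_r=B_r(0)$, and $|S|$ for the Lebesgue measure of $S$. The relation $a\approx b$ means $ca\le b\le Ca$. Unless something else is said, constants depend only on $n,q,\Lambda$ in this section, and also on $D$ in the next one. Set
\[
\gamma=\frac2{2-q},\qquad \kappa=q\gamma=2\gamma-2=\frac{2q}{2-q},\qquad F(x,s)=\frac1q\big(a_+(x)s_+^q+a_-(x)s_-^q\big).
\]
Thus $sf=qF$ and $F\approx|s|^q$. For a solution $u$ of \eqref{sub} we abbreviate $F=F(x,u(x))$ and put
\[
Z=\{u=0\},\qquad d\mu=|u|^qdx,\qquad \Theta(x,r)=\frac{\mu(B_r(x))}{r^{n+\kappa}},\qquad N(x,r)=\Theta(x,r)^{-1/\kappa}.
\]
One should think of $N(x,r)$ as the number of wavelengths of $u$ across $B_r(x)$. Note that $N_u=N(0,1)$.

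For $r\le1$, the function $u_{x,r}(z)=r^{-\gamma}u(x+rz)$ solves an equation of the form \eqref{sub} with the same $\Lambda$, and
\[
\int_{B_1}|u_{x,r}|^q=\Theta(x,r),\qquad \int_{B_1}\big(u_{x,r}^2+|u_{x,r}|^q\big)=r^{-n-\kappa}m(x,r).
\]
Since $|f(x,s)|\le C(1+|s|)$, standard elliptic estimates \cite{GT} give $u\in W^{2,p}_{loc}$ for all $p<\infty$, and
\begin{equation}\label{c1}
\|u_{x,r}\|_{C^1(B_1)}\le C\big(1+\|u_{x,r}\|_{L^2(B_2)}\big).
\end{equation}

Let
\[
e=A\nabla u\cdot\nabla u+F,\qquad \mathcal L=A\nabla u\cdot\nabla u-2F,\qquad T_{ij}=\partial_iu\,(A\nabla u)_j-\tfrac12\mathcal L\,\delta_{ij}.
\]
By \eqref{coef} and the chain rule, which is valid also for $q=1$, we have $\frac12\partial_i\mathcal L=A\nabla u\cdot\nabla\partial_iu-f\,\partial_iu+O(e)$. Hence \eqref{sub} gives
\begin{equation}\label{stress}
\sum_j\partial_jT_{ij}=O(e)\qquad\text{almost everywhere.}
\end{equation}

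Given a centre $y$, we use affine coordinates in which $y=0$ and $A(0)=\mathbb I$. A ball of radius $r$ about the origin in these coordinates lies between the original balls $B_{r/\sqrt\Lambda}(y)$ and $B_{\sqrt\Lambda r}(y)$. As is usual in the frequency function method, which goes back to \cite{GL}, put
\[
\beta=\frac{Ax\cdot x}{|x|^2},\qquad X=\frac{Ax}{\beta},\qquad Xu=X\cdot\nabla u .
\]
Then $\beta=1+O(|x|)$, $|\nabla\beta|\le C$, $DX=\mathbb I+O(|x|)$ and $X\cdot x=|x|^2$. In the original coordinates we denote this vector field by $X_y$. It satisfies
\begin{equation}\label{field}
X_y(z)=z-y+O(|z-y|^2).
\end{equation}
In the coordinates attached to $y$, define
\begin{gather*}
H(r)=r^{1-n}\int_{\partial B_r}\beta u^2,\qquad I(r)=r^{1-n}\int_{\partial B_r}\beta\,u\,Xu,\qquad J_\tau(r)=r^{1-n}\int_{\partial B_r}\beta\,(Xu-\tau u)^2,\\
E(r)=r^{2-n}\int_{B_r}\mathcal L,\qquad P(r)=r^{2-n}\int_{B_r}F.
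\end{gather*}
Observe that $E\ge-2P$ and $E+3P=r^{2-n}\int_{B_r}e$.

\begin{lemma}\label{ident}
There is $C_0\ge1$ such that for almost every $r\le1$ with $\overline B_r$ in the domain of $u$,
\begin{equation}\label{id1}
I=E+(2-q)P,\qquad |rH'-2I|\le C_0rH .
\end{equation}
If $\tau=\tau(r)>0$ is of class $C^1$ and $W=E-\tau H$, then
\begin{equation}\label{id2}
\Big|\,rW'-2\tau W-2J_\tau-\frac4\gamma(\tau-\gamma)P+r\tau'H\,\Big|\le C_0r\,(E+3P+\tau H).
\end{equation}
\end{lemma}

\begin{proof}
Multiplying \eqref{sub} by $u$ and integrating over $B_r$ gives the first relation in \eqref{id1}. The second follows by differentiating $r^nH=\int_{B_r}\dv(u^2Ax)$, since $\dv(Ax)=n+O(|x|)$. Next, \eqref{stress} and $DX=\mathbb I+O(|x|)$ give the Rellich identity
\[
\dv\big(\mathcal LX-2(Xu)A\nabla u\big)=(n-2)\mathcal L-4F+O(|x|)\,e .
\]
Integrating it over $B_r$, we find $rE'=2J_0-4P+O(r)(E+3P)$. Up to the error allowed in \eqref{id2}, therefore,
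\[
rW'=2J_0-4P-2\tau I-r\tau'H .
\]
Now substitute $J_0=J_\tau+2\tau I-\tau^2H$ and then $I=E+\frac2\gamma P$.
\end{proof}

We shall quote four results. The first is due to Soave and Terracini \cite{ST}; the harmonic case is classical.

\begin{lemma}\label{sing}
Let $1\le q<2$, and let $c_+,c_-$ be constants that are both positive or both zero. If $v\not\equiv0$ solves $-\Delta v=c_+v_+^{q-1}-c_-v_-^{q-1}$ in a connected open subset of $\R^n$, then $\{v=|\nabla v|=0\}$ has Hausdorff dimension at most $n-2$.
\end{lemma}

The second is the relative isoperimetric inequality, combined with Federer's criterion for finite perimeter \cite[\S4.5]{Fe}.

\begin{lemma}\label{iso}
If $v$ is continuous on a ball $B\subset\R^n$, then
\[
\Hh^{n-1}(\{v=0\}\cap B)\ge c_n\min_\pm|\{\pm v>0\}\cap B|^{(n-1)/n}.
\]
The same holds with $B$ replaced by a closed connected manifold $(M,g)$ and $c_n$ by $c(M,g)$.
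\end{lemma}

The last two concern the plane, which we identify with $\mathbb C$.

\begin{lemma}\label{belt}
Let $B$ be a disc of radius $r$, and let $\nu,h\in L^\infty(B;\mathbb C)$ with $|\nu|\le k<1$. Then $w_{\bar z}=\nu w_z+h$ has a solution $w\in W^{1,2}(B)$ with $\|w\|_\infty\le C_k\,r\|h\|_\infty$.
\end{lemma}

Here $w$ is the Cauchy transform of $(\mathrm{Id}-\nu\mathcal S)^{-1}h$, where $\mathcal S$ is the Beurling transform and $\nu,h$ are extended by zero. The operator $\mathrm{Id}-\nu\mathcal S$ is invertible on $L^p$ for some $p=p(k)>2$; see \cite[Chapter 5]{AIM}.

\begin{lemma}\label{astala}
Let $B$ be a disc and let $G:2B\to\mathbb C$ be an injective Lipschitz map with $|G_{\bar z}|\le k|G_z|$ almost everywhere, where $k<1$. Put $K=\frac{1+k}{1-k}$. Then for every measurable $S\subset B$,
\[
\frac{|G(S)|}{|G(B)|}\ge c_k\Big(\frac{|S|}{|B|}\Big)^{K}.
\]
\end{lemma}

For $K$-quasiconformal maps of the whole plane this is Astala's theorem; see \cite{As} and \cite[Chapter 13]{AIM}. The stated version follows by writing $G=\Phi\circ\chi$, with $\chi$ a $K$-quasiconformal map of the plane and $\Phi$ conformal on $\chi(2B)$. Indeed, $|\Phi'|$ is comparable to a constant on $\chi(B)$, by quasisymmetry and Koebe's distortion theorem.

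\section{Proof of the main results}\label{s3}

\subsection*{Proof of Theorem \ref{doub}}

We begin with the Carleman inequality. Its left hand side is the elliptic counterpart of the term containing the primitive of the nonlinearity in \cite[Theorem 1.2]{BM}.

\begin{lemma}\label{carl}
Let $r_0=1/(4C_0)$ and $\tau_0\ge4\gamma$. Put $\tau(r)=\tau_0e^{-2C_0r}$ and $W=E-\tau H$, and let $\phi$ satisfy $r\phi'=2\tau-C_0r$. If $0<r<s\le r_0$ and $\overline B_s$ lies in the domain of $u$, then
\begin{equation}\label{car}
\frac{\tau_0}{2\gamma}\int_r^se^{-\phi(t)}P(t)\,\frac{dt}t\le e^{-\phi(s)}W(s)-e^{-\phi(r)}W(r).
\end{equation}
\end{lemma}

\begin{proof}
The right hand side of \eqref{id2} equals $C_0r(W+3P+2\tau H)$, and $-r\tau'H=2C_0r\tau H$. Since $\tau\ge\tau_0/2$, we have $\frac4\gamma(\tau-\gamma)\ge\tau_0/\gamma\ge4$, while $3C_0r\le1$. Hence $rW'\ge r\phi'W+\frac{\tau_0}{2\gamma}P$, and \eqref{car} follows by integration.
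\end{proof}

\begin{proof}[Proof of Theorem \ref{doub}]
\emph{Step 1: One centre.} Let $c_0=1/(32\Lambda)$. We claim that if $R\le r_0$, $B_R(x)\subset B_2$ and
\begin{equation}\label{hyp}
0<m(x,R)\le D'\,m(x,c_0R),
\end{equation}
then $m(x,2r)\le C\,m(x,r)$ for all $r\le R/2$, with $C=C(n,q,\Lambda,D')$.

Pass to the coordinates attached to $x$, and rename $R/\sqrt\Lambda$ as $R$. Writing $m(r)$ for the mass in these coordinates, we have $0<m(R)\le CD'm(R/32)$. It suffices to prove
\begin{equation}\label{goal}
m(2r)\le C\,m(r),\qquad r\le R/64.
\end{equation}
Indeed, a bounded number of applications of \eqref{goal} gives the claim for small radii. Together with \eqref{hyp}, it also gives the claim for radii comparable to $R$.

We first show that $W(R/8)\le0$ if $\tau_0$ is large in terms of $n,q,\Lambda,D'$. In this paragraph the constants do not depend on $\tau_0$. Suppose that $W(R/8)>0$. By \eqref{car}, $W>0$ on $[R/8,R)$. On this interval $E>\tau H\ge0$, so \eqref{id1} gives
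\[
rH'\ge(\tau_0-1)H,\qquad E+3P\le CI\le C(rH'+H).
\]
By the first inequality, $H$ is nondecreasing and $H(R/4)\le2^{1-\tau_0}H(t)$ for $R/2\le t<R$. Hence $H(R/4)\le C2^{-\tau_0}R^{2-n}m(R)$. Integrating the second inequality, we find $s\in[R/8,R/4]$ with $(H+E+3P)(s)\le CH(R/4)$. The Poincar\'e inequality
\[
\int_{B_s}u^2\le Cs\int_{\partial B_s}u^2+Cs^2\int_{B_s}|\nabla u|^2
\]
now yields $m(R/32)\le Cm(s)\le C2^{-\tau_0}m(R)$. This is impossible for large $\tau_0$.

Fix such a $\tau_0$. By \eqref{car}, $W\le0$ on $(0,R/8]$. For $r\le R/32$ apply \eqref{car} with $s=4r$. Since $0\le t\phi'\le2\tau_0$, and $P(t)\ge2^{2-n}P(2r)$ on $[2r,4r]$, we get
\[
P(2r)\le-C\,W(r)\le C\,(H(r)+P(r)).
\]
Moreover, $W\le0$ and \eqref{id1} give $tH'\le(2\tau_0+1)H+CP(2r)$ on $[r,2r]$. By Gronwall's inequality, $Q=H+P$ satisfies $Q(2r)\le CQ(r)$ for $r\le R/32$. Finally,
\[
m(r)\approx r^{-2}\int_0^rt^{n-1}Q(t)\,dt+r^{n-2}P(r).
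\]
The first term is doubling because $Q$ is. For the second, note that $P(2r)\le CQ(4t)\le CQ(t)$ when $r/2\le t\le r\le R/64$, and average in $t$. This proves \eqref{goal}.

\medskip

\emph{Step 2: All centres.} Let $R=\min(r_0,1/8)$. By \eqref{growth} there is $x_0\in B_1$ with $m(x_0,c_0R)\ge c\,m(0,2)$. Suppose that an inequality of this form holds at some $x\in B_{7/4}$. Step 1 gives $m(x,c_0R/2)\ge c'm(0,2)$. So the inequality holds, with a smaller constant, at every point of $B_{7/4}$ within distance $c_0R/2$ of $x$. After a bounded number of steps it holds throughout $B_{7/4}$. Step 1 then gives the first part of \eqref{dbl}, with $r_1=R/2$.

\medskip

\emph{Step 3: The measure $\mu$.} Let $\bar m=r^{-n-\kappa}m(x,r)$ and $\Theta=\Theta(x,r)$. By \eqref{c1} and Step 2,
\begin{equation}\label{c2}
\|u_{x,r}\|_{C^1(B_1)}\le C(1+\bar m^{1/2}).
\end{equation}
Writing $u_{x,r}^2=|u_{x,r}|^{2-q}|u_{x,r}|^q$, we obtain $\bar m\le C\Theta(1+\bar m^{1-q/2})$. Together with $\Theta\le\bar m$ and H\"older's inequality, this shows that
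\begin{equation}\label{equiv}
\Theta\approx\min(\bar m,\bar m^{q/2}).
\end{equation}
The second part of \eqref{dbl} follows from the first and \eqref{equiv}.

\medskip

\emph{Step 4: Manifolds.} If $M$ has a boundary, replace it by its double. The metric of the double is Lipschitz in boundary normal coordinates. The odd extension of $\vf$ in the Dirichlet case, and the even one in the Neumann case, is a weak solution there. The normalization changes only by a factor $2$. So we may assume that $M$ is closed.

Put $u=\la^{-1/(2-q)}\vf$. Then $-\Delta_gu=|u|^{q-2}u$ and $\int_M|u|^q=\la^{-\kappa/2}$. Fix finitely many charts $\psi_j:B_3\to M$ such that the sets $U_j=\psi_j(B_1)$ cover $M$. In each chart $u$ solves \eqref{sub} in $B_2$, with $A=\sqrt{\det g}\,g^{-1}$ and $a_\pm=\sqrt{\det g}$.

Some $U_j$ carries a fixed fraction of $\int_M(u^2+|u|^q)$, so \eqref{growth} holds in that chart. By \eqref{dbl}, every $U_i$ that meets $U_j$ also carries a fixed fraction. As $M$ is connected, \eqref{growth} holds in all the charts, with $D=D(M,g,q)$. Hence $|u|^qdV_g$ is doubling with a constant depending only on $(M,g)$ and $q$. In particular,
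\begin{equation}\label{Nla}
N_{u\circ\psi_j}\approx\sqrt\la\qquad\text{for every }j .
\end{equation}
This completes the proof.
\end{proof}

\begin{rmrk}
It matters that \eqref{car} has boundary terms instead of cutoffs. Multiplying $u$ by a cutoff $\chi$ creates the error $f(x,\chi u)-\chi f(x,u)$. Its square is of size $|u|^{2q-2}$, which is much larger than $|u|^q$ when $u$ is small.
\end{rmrk}

\subsection*{Proof of Theorem \ref{local}}

Let $u$ be as in Theorem \ref{local}. In the next two lemmas $x\in B_{7/4}$, and all radii are at most a small constant $r_2\le r_1$.

\begin{lemma}\label{size}
Let $\Theta=\Theta(x,r)$ and $\vartheta=\frac{2-q}{n+q}$. Then $\|u_{x,r}\|_{C^1(B_1)}\le C(1+\Theta^{1/q})$. If $\Theta\le1$, then
\begin{equation}\label{small}
\sup_{B_1}|u_{x,r}|^{2-q}\le C\Theta^\vartheta,\qquad \frac1{r^2}\int_{B_r(x)}u^2\le C\Theta^\vartheta\mu(B_r(x)),\qquad \int_{B_r(x)}e\le C\mu(B_r(x)).
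\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{c2} and \eqref{equiv}. Let $\Theta\le1$ and $S=\sup_{B_1}|u_{x,r}|$. Since $\|u_{x,r}\|_{C^1(B_1)}\le C$, we have $|u_{x,r}|\ge S/2$ on a subset of $B_1$ of measure at least $cS^n$. Thus $S^{n+q}\le C\Theta$, which gives the first two inequalities in \eqref{small}. The third follows from Caccioppoli's inequality $\int_{B_r(x)}e\le Cm(x,2r)$, together with \eqref{dbl} and \eqref{equiv}.
\end{proof}

The next lemma says that, up to a constant factor, the number of wavelengths does not increase when a ball shrinks.

\begin{lemma}\label{mono}
There is $\theta_0>0$ with the following property. If $\Theta(x,t)\le\theta_0$ for all $t\in[s,r]$, then the quantities centred at $x$ satisfy
\begin{equation}\label{pinch}
0\le \int_s^r\frac{J_\gamma(t)}{P(t)}\,\frac{dt}t\le C\log\frac{C\,\Theta(x,s)}{\Theta(x,r)} .
\end{equation}
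Moreover, without any assumption on $\Theta$,
\begin{equation}\label{qm}
N(x,s)\le C\max(N(x,r),1)\qquad\text{for }s\le r .
\end{equation}
\end{lemma}

\begin{proof}
Let
\[
V(t)=t^{-2\gamma}(\gamma H-E)=t^{-2\gamma}\big((2-q)P+\gamma H-I\big).
\]
Suppose that $\Theta=\Theta(x,t)\le\theta_0$. If $\theta_0$ is small, \eqref{dbl} allows us to use \eqref{small} on $B_{2\sqrt\Lambda t}(x)$. Using also the trace inequality, we have $P\approx t^{2\gamma}\Theta$ and $|E|+H\le Ct^{2\gamma}\Theta$ on $[t,2t]$. So $V(t)\le C\Theta$, and \eqref{id2} with $\tau\equiv\gamma$ gives
\begin{equation}\label{Vp}
t'V'(t')=-2(t')^{-2\gamma}J_\gamma(t')+O(t)\,\Theta,\qquad t\le t'\le2t .
\end{equation}
By the Cauchy--Schwarz inequality and \eqref{small},
\[
\int_t^{2t}|I(t')|\,\frac{dt'}{t'}\le Ct^{1-n}\int_{B_{2\sqrt\Lambda t}(x)}|u||\nabla u|\le Ct^{2\gamma}\Theta^{1+\vartheta/2}.
\]
Hence $V(t')\ge c\Theta-C\Theta^{1+\vartheta/2}$ for some $t'\in[t,2t]$, and $V(t)\ge V(t')-Ct\Theta$ by \eqref{Vp}. For small $\theta_0$ and $r_2$ we conclude that $V(t)\approx\Theta(x,t)$. Now \eqref{Vp} gives $-t(\log V)'\ge cJ_\gamma/P-Ct$ on $[s,r]$, and \eqref{pinch} follows by integration.

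In proving \eqref{qm} we may assume that $\Theta(x,s)<\theta_0$. Let $r'\le r$ be maximal with $\Theta(x,\cdot)\le\theta_0$ on $[s,r']$. By \eqref{pinch}, $\Theta(x,s)\ge c\,\Theta(x,r')$. Since either $r'=r$ or $\Theta(x,r')=\theta_0$, this gives \eqref{qm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $r_*$ be a constant much smaller than $r_2$, to be fixed in Step 2. Call $(x,r)$ \emph{admissible} if $r\le r_*$ and $|x|+2r\le3/2$. For such a pair put
\[
N^*(x,r)=\sup\{N(y,s):\ s>0,\ |y-x|+2s\le2r\}.
\]
By \eqref{qm} and \eqref{dbl},
\begin{equation}\label{star}
N(x,r)\le N^*(x,r)\le C\max(N(x,r),1).
\end{equation}
If $|y-x|\le r$ and $s\le r/2$, then $(y,s)$ is admissible and $N^*(y,s)\le N^*(x,r)$. Define
\[
\mathcal A(L)=\sup\big\{r^{1-n}\Hh^{n-1}(Z\cap\overline B_r(x)):\ (x,r)\text{ admissible},\ N^*(x,r)\le L\big\},
\]
with $\sup\emptyset=0$.

\medskip

\emph{Step 1: For each $L$ we have $\mathcal A(L)\le C_L<\infty$.} We claim that there are $r_L,C_L'>0$ with the following property. If $(x,r)$ is admissible, $r\le r_L$ and $N(x,r)\le L$, then
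\begin{equation}\label{cover}
Z\cap\overline B_r(x)\subset S\cup\bigcup_i\overline B_{s_i}(y_i),\qquad \Hh^{n-1}(S)\le C_L'r^{n-1},\qquad \sum_is_i^{n-1}\le\tfrac12r^{n-1},
\end{equation}
for some set $S$ and finitely many balls with $|y_i-x|\le r$ and $s_i\le r/2$.

Suppose not. Then there are solutions $u_j$, with the same $n,q,\Lambda,D$, and pairs $(x_j,r_j)$ with $r_j\to0$ and $N_j=N(x_j,r_j)\le L$, for which \eqref{cover} fails with $C_L'=j$. Let $v_j=N_j^{\gamma}(u_j)_{x_j,r_j}$. Then
\[
\int_{B_1}|v_j|^q=1,\qquad \dv\big(A_j(x_j+r_jz)\nabla v_j\big)+N_j^2f_j(x_j+r_jz,v_j)=0 .
\]
By Lemma \ref{size} and \eqref{dbl}, the $v_j$ are uniformly bounded on $B_3$. A subsequence converges in $C^1(\overline B_2)$, and weakly in $W^{2,2}(B_2)$, to some $v\not\equiv0$. After a linear change of variables, $v$ solves an equation as in Lemma \ref{sing}. When $q=1$ we use here that $D^2v=0$ almost everywhere on $\{v=0\}$.

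The compact set $\{v=|\nabla v|=0\}\cap\overline B_1$ is therefore $\Hh^{n-1}$-null. Cover it by finitely many open balls centred in it, with radii $\rho_i\le1/2$ and $\sum\rho_i^{n-1}\le1/2$. On the rest of $\overline B_1$ the function $|v|+|\nabla v|$ is bounded below. By $C^1$ convergence, for large $j$ the zeros of $v_j$ in this remainder lie on a bounded number of uniformly Lipschitz graphs. This contradicts the choice of $u_j$, and \eqref{cover} is proved.

If $N^*(x,r)\le L$ and $r\le r_L$, we can apply \eqref{cover} to each of the new balls, and repeat indefinitely. The sets $S$ so obtained have total measure at most $2C_L'r^{n-1}$. For every $j$, the rest of $Z\cap\overline B_r(x)$ is covered by balls with $\sum s_i^{n-1}\le2^{-j}r^{n-1}$, so it is $\Hh^{n-1}$-null. If $r>r_L$, we first cover $\overline B_r(x)$ by a bounded number of balls of radius $r_L/2$.

\medskip

\emph{Step 2: The polynomial bound.} We shall prove that
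\begin{equation}\label{rec}
\mathcal A(L)\le\tfrac12\mathcal A(L)+C\mathcal A(L/2)\qquad\text{for }L\ge L_0 .
\end{equation}
Fix an admissible pair $(x,r)$ with $N^*(x,r)\le L$. Let $\ve\le\min(1/2,\Lambda^{-1/2})$ and an integer $j_1\ge1$ be constants to be chosen. Put $t_j=\ve^jr$ and
\[
Y=\{y\in\overline B_r(x):\ N^*(y,t_{j_1})>L/2\}.
\]
Let $y\in Y$ and let $L$ be large. Then
\begin{equation}\label{flat}
N(y,t)\approx L\qquad\text{for }t_{j_1}\le t\le8\sqrt\Lambda\,r,
\end{equation}
with constants independent of $\ve$ and $j_1$. The lower bound comes from \eqref{star} and \eqref{qm}. The upper bound comes from $N^*(x,r)\le L$ when $t\le r/2$, and then from the monotonicity of $t\mapsto\mu(B_t(y))$ when $t>r/2$. Set
\[
\Pi(y,t)=\frac1{t^2\mu(B_t(y))}\int_{B_{8t}(y)\setminus B_t(y)}(X_yu-\gamma u)^2 .
\]
By \eqref{dbl}, $\Pi(y,t)$ is at most a constant times the integral of $J_\gamma/P$ over $[t/\sqrt\Lambda,8\sqrt\Lambda t]$ with respect to logarithmic measure. So \eqref{pinch} and \eqref{flat} give
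\begin{equation}\label{sum}
\sum_{0\le j<j_1}\Pi(y,t_j)\le C_1\qquad\text{for }y\in Y,
\end{equation}
where $C_1$ is independent of $\ve$, $j_1$ and $L$.

\smallskip

\emph{Claim.} There are $\delta_0,r_*,L_0$, depending on $\ve$ but not on $j_1$, with the following property. If $L\ge L_0$, $z\in Y$ and $t=t_j$ with $j<j_1$, then the set $\{y\in Y\cap\overline B_t(z):\Pi(y,t)\le\delta_0\}$ lies within distance $\ve t$ of an affine plane of dimension $n-2$.

\smallskip

Otherwise the set contains points $y_1,\dots,y_n$ such that each $y_i$, $i\geq 2$, is at distance more than $\ve t$ from the affine hull of its predecessors. Let $\mathbf n$ be a unit normal to the hyperplane through them, and let $z'=y_1+4t\mathbf n$. The vectors $(z'-y_i)/t$ have lengths between $4$ and $5$, and their determinant has modulus at least $4\ve^{n-1}$. Take $\ve'$ and $r_*$ small in terms of $\ve$. By \eqref{field}, the determinant of the vectors $X_{y_i}/t$ has modulus at least $\ve^{n-1}$ throughout $B'=B_{\ve't}(z')$. Hence
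\[
t^2|\nabla u|^2\le C_\ve\Big(u^2+\sum_{i=1}^n(X_{y_i}u-\gamma u)^2\Big)\qquad\text{in }B' .
\]
Test \eqref{sub} with $u\chi^2$, where $\chi$ is a cutoff between $\frac12B'$ and $B'$. Using \eqref{small}, \eqref{flat} and \eqref{dbl}, we get
\[
\mu(\tfrac12B')\le C\int_{B'}|\nabla u|^2+\frac{C_\ve}{t^2}\int_{B'}u^2\le C_\ve\big(\delta_0+L^{-\kappa\vartheta}\big)\mu(B_t(z)).
\]
But $\mu(\frac12B')\ge c_\ve\mu(B_t(z))>0$ by \eqref{dbl}. This is a contradiction for small $\delta_0$ and large $L_0$, and the Claim follows.

\smallskip

Classify the points $y\in Y$ according to the set of indices $j<j_1$ for which $\Pi(y,t_j)>\delta_0$. Call these indices bad. By \eqref{sum} each point has at most $j_0=C_1/\delta_0$ bad indices, so there are at most $(j_1+1)^{j_0}$ classes.

Cover each class successively by closed balls of radii $t_0,t_1,\dots,t_{j_1}$ centred in the class. At the start we need at most $C_n$ balls, where $C_n$ depends only on $n$. In passing from $t_j$ to $t_{j+1}$, the number of balls is multiplied by at most $C_n\ve^{-n}$ if $j$ is bad. By the Claim it is multiplied by at most $C_n\ve^{2-n}$ otherwise. Thus $Y$ is covered by $\nu$ balls of radius $t_{j_1}$ centred in $Y$, where
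\[
\nu\,\ve^{j_1(n-1)}\le C_n(j_1+1)^{j_0}\ve^{-2j_0}(C_n\ve)^{j_1}.
\]
Fix $\ve$ with $C_n\ve\le1/2$. This fixes $\delta_0,r_*,L_0$ and $j_0$. Then fix $j_1$ so large that the right hand side is at most $1/2$.

The set $\overline B_r(x)\setminus Y$ is covered by a bounded number of balls of radius $t_{j_1}$ centred in it, and each of these has $N^*\le L/2$. This proves \eqref{rec}. Since $\mathcal A(L)\le C_L<\infty$ by Step 1, we deduce that $\mathcal A(L)\le CL^\alpha$ for $L\ge1$.

Finally, cover $B_1$ by a bounded number of balls $B_{r_*}(x)$ with $x\in B_1$. By \eqref{dbl} and \eqref{star}, $N^*(x,r_*)\le C(1+N_u)$. This gives \eqref{up}.

It also gives the last assertion of the theorem. If $x$ lies in the support of a solution in a connected open set, then for small $r$ the function $u_{x,r}$ satisfies \eqref{growth} with some $D$. By \eqref{dbl} the support is open, so it is the whole set, and \eqref{up} applies near every point.

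\medskip

\emph{Step 3: The lower bound.} We first show that for a small constant $\theta_1$,
\begin{equation}\label{sign}
\Theta(y,s)=\theta_1,\quad y\in B_{1/2},\quad s\le r_*\qquad\Longrightarrow\qquad|\{\pm u>0\}\cap B_s(y)|\ge cs^n .
\end{equation}
Let $v=u_{y,s}$, and denote the rescaled coefficients again by $A$ and $f$. Put $h=(1-|z|^2)_+$. Then
\[
\dv(A\nabla h^3)=24h\,Az\cdot z-6h^2\dv(Az)\ge ch-Ch^2\ge-C_2h^3 .
\]
Testing the equation with $h^3$, we obtain
\[
\int f(z,v)\,h^3=-\int v\,\dv(A\nabla h^3)\le C_2\int v_+h^3+C\int_{B_1}v_- .
\]
By \eqref{small} we can fix $\theta_1$ so small that $|v|\le1$ and $C_2v_+\le\frac1{2\Lambda}v_+^{q-1}$ in $B_1$. Then $\int v_+^{q-1}h^3\le C|\{v<0\}\cap B_1|$. With \eqref{dbl} this gives
\[
c\,\theta_1\le\int_{B_{1/2}}|v|^q\le C|\{v<0\}\cap B_1| .
\]
The same argument applies to $-v$, and \eqref{sign} follows.

Now let $s_0=b/N_u$, where $b$ is a large constant, and assume that $N_u\ge b/r_*$. By Fubini's theorem,
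\[
\int_{B_{1/2}}\Theta(y,s_0)\,dy\le|B_1|\,s_0^{-\kappa}\mu(B_1)=|B_1|\,b^{-\kappa}.
\]
Fix $b$ so that this forces $\Theta(y,s_0)<\theta_1$ on at least half of $B_{1/2}$. By Step 2, $|Z|=0$. If $y\notin Z$, then $\Theta(y,s)\to\infty$ as $s\to0$. So for almost every $y$ in that half there is $s(y)<s_0$ with $\Theta(y,s(y))=\theta_1$. Vitali's lemma selects disjoint balls $B_{s_i}(y_i)\subset B_1$ among these, with $\sum s_i^n\ge c$. By \eqref{sign} and Lemma \ref{iso},
\[
\Hh^{n-1}(Z\cap B_1)\ge c\sum_is_i^{n-1}\ge\frac c{s_0}\ge cN_u .
\]
This is \eqref{low}.

\medskip

\emph{Step 4: The sharp upper bound in the plane.} Let $n=2$. Fix a point of $B_1$ and pass to the coordinates attached to it. By \eqref{dbl}, the values of $N$ computed with the discs of the new coordinates are comparable to the old ones. So near the origin we can still use \eqref{qm} and Step 1, as well as \eqref{small} when $N$ is large. It suffices to show, for one small constant $r$, that
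\begin{equation}\label{aim}
\Hh^1(Z\cap B_r)\le CN_u
\end{equation}
when $N_u$ is large, because Step 2 covers bounded values of $N_u$.

Since $q<2$, we can fix $k$ with
\begin{equation}\label{kk}
\frac q2<k<\frac{2q}{2+q}.\qquad\text{Then }k<1\ \text{ and }\ \frac{1-k}k>\frac1\kappa .
\end{equation}
Let $\ve\le1/4$ be a new small constant, to be chosen in (b). Then choose $r\le\ve$ much smaller than $r_*$, and a large $L\geq1$ with $L^{-\kappa\vartheta}\le\ve$. The constants in the terms $O(\ve)$ below do not depend on these choices.

\smallskip

\emph{(a) The local scale.} For $y\in B_{5r}$ let $s_L(y)$ be the largest $s\in(0,r]$ with $N(y,s)\le L$. Let $s_L(y)=0$ if there is no such $s$. We have
\[
N(y,s)\ge s^{1+2/\kappa}\mu(B_{6r})^{-1/\kappa}\ge cs^{1+2/\kappa}N_u,
\]
so $s_L\le\ve r/2$ once $N_u$ is large. For $0<\delta\le\ve r/2$ put
\[
\ell_0(y)=\sup_{y'\in B_{5r}}\big(s_L(y')-\ve|y-y'|\big),\qquad \ell=\ell_0+\delta,\qquad \rho(y)=\frac{\mu(B_{\ell(y)}(y))}{\ell(y)^2}.
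\]
The functions $\ell_0$ and $\ell$ are $\ve$-Lipschitz, and $s_L\le\ell_0<\ell\le\ve r$ on $B_{5r}$. Therefore
\begin{equation}\label{big}
N(y,\ell(y))>L,\qquad\text{and in particular}\qquad\frac1\ell\le\rho^{-1/\kappa}.
\end{equation}
In the opposite direction,
\begin{equation}\label{notbig}
N(y,\ell_0(y))\le C_\ve L\qquad\text{whenever }\ell_0(y)>0 .
\end{equation}
To see this, choose $y'$ such that $s=s_L(y')$ satisfies $s-\ve|y-y'|\ge\ell_0(y)/2$. Then $B_s(y')\subset B_{2s/\ve}(y)$, so $N(y,2s/\ve)\le C_\ve N(y',s)\le C_\ve L$. Since $\ell_0(y)\le2s/\ve\le r$, \eqref{notbig} follows from \eqref{qm}.

\smallskip

\emph{(b) A quasiconformal map.} Consider the continuous complex $1$-form
\[
\omega=(T_{22}-iT_{12})\,dx_1+(iT_{11}-T_{21})\,dx_2 .
\]
By \eqref{stress}, $|d\omega|\le Ce$. Since $A=\mathbb I+O(\ve)$ on $B_{6r}$, the definition of $T$ gives
\begin{equation}\label{om}
\omega=F\,dz-\tfrac12(\partial_1u+i\partial_2u)^2\,d\bar z+O(\ve)\,e .
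\end{equation}
Fix $\eta\in C_0^\infty(B_1)$ with $\eta\ge0$, $\int\eta=1$, and $\eta>0$ on $\overline B_{1/2}$. For $|\xi|\le1$ let $\Psi_\xi(y)=y+\ell(y)\xi$. This map is bi-Lipschitz, with $D\Psi_\xi=\mathbb I+O(\ve)$. On $B_{4r}$ we average functions and forms in the manner of de Rham:
\[
\langle h\rangle=\int(h\circ\Psi_\xi)\,\eta(\xi)\,d\xi,\qquad \widetilde\omega=\int(\Psi_\xi^*\omega)\,\eta(\xi)\,d\xi=b_1\,dz+b_2\,d\bar z .
\]
By \eqref{big}, \eqref{small} and \eqref{dbl}, $\langle e\rangle\approx\langle F\rangle\approx\rho$. Pullback by a bi-Lipschitz map commutes with $d$ in the sense of distributions. Hence $d\widetilde\omega=b_3\,dz\wedge d\bar z$ with $|b_3|\le C\langle F\rangle$.

For fixed $y$ let $\eta_y(x)=\ell(y)^{-2}\eta\big((x-y)/\ell(y)\big)$, and test \eqref{sub} with $u\eta_y$. By \eqref{small} and the choice of $L$,
\[
\langle A\nabla u\cdot\nabla u\rangle(y)=q\langle F\rangle(y)+\frac12\int u^2\dv(A\nabla\eta_y)=(q+O(\ve))\langle F\rangle(y).
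\]
Together with \eqref{om}, this yields
\begin{equation}\label{bb}
b_1=(1+O(\ve))\langle F\rangle,\qquad |b_2|\le\Big(\frac q2+O(\ve)\Big)\langle F\rangle .
\end{equation}
In particular $|b_2|\le k|b_1|$ if $\ve$ is small.

By Lemma \ref{belt} there is $w\in W^{1,2}(B_{4r})$ with
\[
b_1w_{\bar z}=b_2w_z+b_3,\qquad |w|\le Cr\le C\ve .
\]
Then $d(e^w\widetilde\omega)=e^w(b_2w_z-b_1w_{\bar z}+b_3)\,dz\wedge d\bar z=0$. So $e^w\widetilde\omega=dG$ for a Lipschitz map $G:B_{4r}\to\mathbb C$. We now fix $\ve$ so small that \eqref{bb} gives, almost everywhere,
\begin{equation}\label{GG}
|G_{\bar z}|\le k|G_z|,\qquad \det DG\approx\rho^2,\qquad \operatorname{Re}G_z-|G_{\bar z}|\ge c\rho .
\end{equation}
The function $\rho$ is continuous and positive on $\overline B_{4r}$. By the last inequality in \eqref{GG}, the symmetric part of $DG$ is therefore uniformly positive definite on the convex set $B_{4r}$. Hence $G$ is injective.

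\smallskip

\emph{(c) Area distortion.} Let $B=B_{2r}$, and let $\bar\rho$ be the mean of $\rho$ over $B$. If $x\in B_r$ and $|y-x|<\ell(x)/2$, then $y\in B$, $\ell(y)\approx\ell(x)$ and $x\in B_{\ell(y)}(y)$. By Fubini's theorem and \eqref{dbl},
\[
\bar\rho\ge cr^{-2}\mu(B_r)\ge c\,N_u^{-\kappa}.
\]
Let $S_t=\{y\in B:\rho(y)<t\bar\rho\}$. By \eqref{GG} and Jensen's inequality,
\[
|G(S_t)|\le Ct^2\bar\rho^2|S_t|,\qquad |G(B)|\ge c\bar\rho^2|B| .
\]
Lemma \ref{astala} now gives $(|S_t|/|B|)^{K-1}\le Ct^2$, that is,
\[
|S_t|\le Ct^{(1-k)/k}|B| .
\]
By \eqref{kk} the exponent exceeds $1/\kappa$. Hence, using \eqref{big},
\[
\int_B\frac{dy}\ell\le\int_B\rho^{-1/\kappa}\,dy\le C|B|\,\bar\rho^{-1/\kappa}\le CN_u .
\]
No constant here depends on $\delta$. Letting $\delta\to0$, we conclude by monotone convergence that
\begin{equation}\label{int}
\int_B\frac{dy}{\ell_0}\le CN_u .
\end{equation}

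\smallskip

\emph{(d) Summation.} Let $\Gamma=\{\ell_0=0\}\cap\overline B_r$, and let $\Gamma_t$ be its $t$-neighbourhood. By \eqref{int}, $|\Gamma|=0$. Since $\ell_0\le t$ on $\Gamma_t$, we have $t^{-1}|\Gamma_t|\le\int_{\Gamma_t}\ell_0^{-1}\to0$ as $t\to0$. Thus $\Hh^1(\Gamma)=0$.

By Vitali's lemma, $B_r\setminus\Gamma$ is covered by discs $B^i=B_{\ell_0(y_i)}(y_i)$, with $y_i\in B_r\setminus\Gamma$, such that the discs $\frac15B^i\subset B$ are disjoint. By \eqref{notbig}, \eqref{star} and Step 1,
\[
\Hh^1(Z\cap B^i)\le C\ell_0(y_i)\le C\int_{\frac15B^i}\frac{dy}{\ell_0}.
\]
Summing over $i$ and using \eqref{int}, we obtain \eqref{aim}. So \eqref{up} holds with $\alpha=1$ when $n=2$.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}

\begin{proof}
As in Step 4 of the proof of Theorem \ref{doub}, we may assume that $M$ is closed. We showed there that Theorem \ref{local} applies in each chart with $D=D(M,g,q)$. By \eqref{Nla},
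\[
\Hh^{n-1}(\{\vf=0\})\le C(1+\sqrt\la)^\alpha,
\]
with $\alpha=1$ if $n=2$. Likewise $\Hh^{n-1}(\{\vf=0\})\ge c\sqrt\la$ whenever $\la\ge\la_0$, where $\la_0=\la_0(M,g,q)\geq1$.

It remains to treat $\la\le\la_0$. Since $\int_M|\nabla\vf|^2=\la$ and $\int_M|\vf|^q=1$, elliptic estimates give $\|\vf\|_\infty\le C$. Integrating \eqref{eig} over $M$, we find
\[
\int_M\vf_+^{q-1}=\int_M\vf_-^{q-1}\ge\frac1{2\|\vf\|_\infty}.
\]
So both $\{\vf>0\}$ and $\{\vf<0\}$ have volume at least $c$. Lemma \ref{iso} gives $\Hh^{n-1}(\{\vf=0\})\ge c\ge c'\sqrt\la$. The Poincar\'e inequality applied to $\vf_+$ and $\vf_-$ gives $\la\ge c$, so that $1+\sqrt\la\le C\sqrt\la$. The theorem follows.
\end{proof}

\end{document}
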